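# The sharp range of the deleted product criterion for almost r-embeddings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mabillard and Wagner showed that the deleted product criterion decides whether an $m$-complex admits an almost $r$-embedding in $\mathbb R^d$ when $rd\ge(r+1)m+3$. We enlarge this range for every $r\ge3$. The new range is governed by the next prime power after $r$. It is optimal when $r$ is not a prime power. For large $d$ it is also optimal for every prime $r\ge3$ and for all $3\le r<32$.

## 1. Introduction

Let $K$ be a finite simplicial complex. A continuous map $f:K\to\mathbb R^d$ is an *almost $r$-embedding* if the images of any $r$ pairwise disjoint simplices have no common point. The *deleted product* $K^r_\Delta\subset K^r$ is the union of the products of $r$ pairwise disjoint simplices. Put
$$W_r^d=\Big\{(y_1,\dots,y_r)\in(\mathbb R^d)^r:\sum y_i=0\Big\},\qquad \bar f(x_1,\dots,x_r)=\Big(f(x_i)-\tfrac1r\sum_jf(x_j)\Big)_{i=1}^r .$$
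The symmetric group $\mathfrak S_r$ acts on $K^r_\Delta$ and $W_r^d$ by permuting entries. The map $f$ is an almost $r$-embedding exactly when $\bar f$ has no zero on $K^r_\Delta$. So the following condition is necessary.

**(DP)** There is an $\mathfrak S_r$-equivariant map $K^r_\Delta\to W_r^d\setminus\{0\}$.

### Previous results

Let $\dim K\le m$.

* Mabillard and Wagner [MW] showed that (DP) is sufficient when $rd\ge(r+1)m+3$, and asked whether this inequality is needed. Skopenkov [Sk] criticised their proof and gave another one. The case $r=2$ goes back to Haefliger and Weber.
* Avvakumov, Mabillard, Skopenkov and Wagner [AMSW] added the case $(m,d)=(2r-2,2r)$ for $r\ge3$. Blagojević, Frick and Sadovek [BFS] extended this to faces of unequal dimensions, still with isolated generic $r$-fold points.
* Avvakumov, Karasev and Skopenkov [AKS] proved that (DP) always holds if $r$ is not a prime power and $d\ge2$. They deduced that, for such $r$, every $m$-complex almost $r$-embeds in dimension $m+\lceil (m+3)/r\rceil$.

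To my knowledge, no wider range of sufficiency was known.

### New results

For $r\ge3$, let $r^+$ be the least prime power greater than $r$, and put
$$q=q(r)=\begin{cases}r^+&\text{if $r$ is not a prime power,}\\ \min(r^+,\,r+p-1)&\text{if $r$ is a power of the prime $p$.}\end{cases}$$
By Bertrand's postulate, $r+1\le q\le r^+\le 2r-2$.

**Theorem A.** *Let $r\ge3$, $\dim K\le m$ and*
$$(q-1)d\ \ge\ qm+q-r+1.\tag{1}$$
*Then $K$ admits an almost $r$-embedding in $\mathbb R^d$ if and only if (DP) holds.*

*More generally, let $Z\subset K^r_\Delta$ be an invariant subcomplex with an equivariant map to $W_r^d\setminus\{0\}$. Then there is a map $f:K\to\mathbb R^d$ such that $\bar f$ has no zero on $Z$.*

In terms of the codimension $k=d-m$, inequality (1) reads
$$m\le (q-1)(k-1)+r-2.\tag{2}$$
The Mabillard–Wagner range is $m\le rk-3$. Since $q\ge r+1$, Theorem A always covers $rd\ge(r+1)m+2$, which includes the case of [AMSW]. When $q>r+1$, it also improves the asymptotic ratio $d/m$.

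| $r$ | Mabillard–Wagner | Theorem A |
|---|---|---|
| 3 | $3d\ge4m+3$ | $3d\ge4m+2$ |
| 5 | $5d\ge6m+3$ | $6d\ge7m+3$ |
| 13 | $13d\ge14m+3$ | $15d\ge16m+4$ |
| 20 | $20d\ge21m+3$ | $22d\ge23m+4$ |

**Theorem B.** *Let $r\ge3$ and $(r^+-1)d\le r^+m+r^+-r$. Assume $d\ge2$ if $r$ is not a prime power, and $d\ge4r^+$ if it is. Then some complex of dimension at most $m$ satisfies (DP) but has no almost $r$-embedding in $\mathbb R^d$.*

For these $d$, therefore, (1) is the exact range of the criterion whenever $q=r^+$. This equality holds for all non-prime-powers, all odd primes, and all $3\le r<32$. I do not settle sharpness when $q<r^+$, or for prime powers with $d<4r^+$.

Theorems A and B, together with the existence of equivariant maps from [AKS], give the following.

**Corollary C.** *Let $r$ not be a prime power, and let $m\ge2$. The least $d$ such that every finite $m$-complex admits an almost $r$-embedding in $\mathbb R^d$ is*
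$$m+\left\lceil\frac{m+r^+-r+1}{r^+-1}\right\rceil .$$

### Method

The proof uses no Whitney trick. The first $m$ coordinates of $f$ are built by an adaptation of the Gromov–Eliashberg removal of singularities [GE, Sz]. They give a map with finite fibres.

The only obstruction to finding the remaining coordinates is a stable cohomotopy Euler class, in the sense of [CJ, KW]. We decompose it over the intersection poset of a subspace arrangement, as is customary for arrangements. We then show that it vanishes by a dimension count, a transfer argument in the spirit of Özaydin [Öz], and an eigenvalue argument modelled on Adams operations.

## 2. The first $m$ coordinates

Let $K$ and $Z$ be as in Theorem A.

**Lemma 1.** *Suppose that $r\ge3$, $k=d-m\ge1$ and $m\le(2r-2)(k-1)+r-3$. Then there are a PL map $g:K\to\mathbb R^m$ with finite fibres and an equivariant map $F:Z\to W_r^k$ such that $\bar g$ and $F$ have no common zero on $Z$.*

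*Proof.* Realise $K$ in a Euclidean space. We use the usual semialgebraic dimension count. Suppose that each point of a semialgebraic set $X$ imposes, semialgebraically, $c$ independent affine conditions on a finite-dimensional parameter. Then for a generic parameter, the points whose conditions hold form a set of dimension at most $\dim X-c$.

For $a=0,\dots,m$ we construct a continuous $g:K\to\mathbb R^a$ and an equivariant $F:Z\to W_r^{d-a}$ such that $\bar g$ and $F$ have no common zero. The case $a=0$ is the hypothesis on $Z$. Since $Z$ is compact, the property survives small uniform perturbations.

Let $a<m$. Write $F=(F_1,F')$, with values in $W_r^1\oplus W_r^{d-a-1}$. By approximation and averaging, we may assume that $g,F_1,F'$ are polynomial. Choose $(g,F')$ generic among polynomial pairs of a large bounded degree with $F'$ equivariant. Put
$$\Sigma=\{z\in Z:\bar g(z)=0,\ F'(z)=0\}.$$
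Then $F_1$ has no zero on $\Sigma$.

Say that $z,z'\in Z$ *overlap* if their sets of entries share exactly $j$ points, where $1\le j\le r-1$. For given $j$, such pairs form a set of dimension at most $(2r-j)m$.

The requirement $z,z'\in\Sigma$ imposes $(2r-j-1)a$ linear conditions on $g$ and $(2r-2)(d-a-1)$ on $F'$. They are independent by polynomial interpolation, because $z$ and $z'$ lie in different free orbits. Hence the overlapping pairs in $\Sigma$ have dimension at most
$$\begin{aligned}&(2r-j)m-(2r-j-1)a-(2r-2)(d-a-1)\\&\qquad=m-(2r-2)(k-1)-(j-1)(m-a)\ \le\ r-3.\end{aligned}$$
Let $\Sigma_0$ be the closure of the set of points of $\Sigma$ that overlap another point of $\Sigma$. It is invariant and semialgebraic, and $\dim\Sigma_0\le r-3$.

Choose a generic polynomial $\phi:K\to\mathbb R$ of large degree. Since $\dim(\Sigma_0\times[0,\infty))<r-1$, we have $\bar\phi(z)+tF_1(z)\ne0$ for all $z\in\Sigma_0$ and $t\ge0$. So $\Sigma_0$ lies in the invariant open set
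$$O=\{z\in\Sigma:\text{the segment from $\bar\phi(z)$ to $F_1(z)$ misses }0\}.$$
Take a continuous invariant $\beta:\Sigma\to[0,1]$ that equals $0$ on $\Sigma_0$ and $1$ outside $O$. The map $G=\beta\cdot(F_1-\bar\phi)$ is equivariant and vanishes on $\Sigma_0$. Moreover, $\bar\phi+G$ has no zero on $\Sigma$.

For $z=(x_1,\dots,x_r)\in\Sigma$, put $u(x_1)=G(z)_1$. This is well defined. Indeed, two points of $\Sigma$ with the same first entry either differ by a permutation fixing $1$, or overlap and so both lie in $\Sigma_0$.

By compactness, $u$ is continuous on the closed set $\mathrm{pr}_1\Sigma$. Extend it continuously to $K$. Equivariance gives $u(x_i)=G(z)_i$ for all $i$, so $\bar u=G$ on $\Sigma$. The maps $(g,\phi+u)$ and $F'$ complete the inductive step.

At $a=m$, approximate $g$ by a generic PL map to $\mathbb R^m$. It has finite fibres because $\dim K\le m$. ∎

## 3. Stable Euler classes of diagrams

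A *diagram* is a covariant functor on a finite poset $P$. Subsets of $P$ carry the induced order, and $|P|$ denotes the order complex.

A *section* of a diagram of spaces $U$ is a point of $\operatorname{holim}_PU$, that is, a natural family of maps $|P_{\le x}|\to U(x)$. The existence of a section is invariant under objectwise weak equivalences. In particular, a diagram of contractible spaces has a section.

We use two standard facts about an order-preserving map $\varphi:P'\to P$ (see [BK, Ch. XI]).

* *Kan extension.* We have $\operatorname{holim}_{P'}C\simeq\operatorname{holim}_P\varphi_*C$, where $(\varphi_*C)(x)=\operatorname{holim}_{\varphi^{-1}(P_{\ge x})}C$.
* *Cofinality.* If every $|\varphi^{-1}(P_{\le x})|$ is contractible, then pulling back along $\varphi$ does not change homotopy limits.

Let $\mathbb S$ be the sphere spectrum. For a diagram of spectra $C$, put $H(P;C)=\pi_0\operatorname{holim}_PC$. This is the group of maps from the constant diagram $\mathbb S$ to $C$ in the homotopy category of diagrams.

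For a diagram of spaces $U$, define $C(U)$ and the *Euler class* $e(U)\in H(P;C(U))$ by the cofibre sequence
$$\Sigma^\infty U_+\longrightarrow\mathbb S\xrightarrow{\,e(U)\,}C(U).$$
Thus $C(U)$ is the suspension spectrum of the unreduced suspension of $U$. The Euler class is natural for maps of diagrams and for pullbacks. It vanishes if $U$ has a section. For objectwise joins,
$$C(U*U')\simeq C(U)\wedge C(U'),\qquad e(U*U')=e(U)\wedge e(U').$$

**Lemma 2.**

(a) *Suppose that every $U(x)$ is $c$-connected, where $c\ge1$, and that $\dim|P|\le2c+1$. If $e(U)=0$, then $U$ has a section.*

(b) *Let $\Omega\to U$ be a map of diagrams. Suppose that each $\Omega(x)$ has $s$ components, all contractible, and that the structure maps of $\Omega$ are homotopy equivalences. Then a power of $s$ annihilates $e(U)$.*

(c) *Let $P=A\cup B$ as a set, and let $s\in\mathbb Z$. If $e(U)|_A=0$ and $s\,e(U')|_B=0$, then $s\,e(U*U')=0$.*

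*Proof.* (a) Let $\hat U$ be the homotopy fibre of $\Omega^\infty\Sigma^\infty U_+\to\Omega^\infty\mathbb S$ over $1$. The equation $e(U)=0$ says that $\hat U$ has a section.

After a choice of base point, the natural map $U(x)\to\hat U(x)$ is the stabilisation map $U(x)\to\Omega^\infty\Sigma^\infty U(x)$. It is $(2c+1)$-connected by Freudenthal's theorem. Replace $U\to\hat U$ by an objectwise fibration, and lift the section for one $x$ at a time, in increasing order. Each step is a lifting problem for the pair $(|P_{\le x}|,|P_{<x}|)$. This pair has dimension at most $2c+1$, so the problem is solvable.

(b) The diagram $\pi_0\Omega$ is an $s$-sheeted covering of $|P|$. It has a transfer $\mathbb S\to\Sigma^\infty\Omega_+$. The composite $\theta:\mathbb S\to\Sigma^\infty\Omega_+\to\mathbb S$ has degree $s$ at every point. Hence $s-\theta$ is nilpotent in $H(P;\mathbb S)$, the stable cohomotopy ring of the finite complex $|P|$.

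Since $\theta$ factors through $\Sigma^\infty U_+$, we have $e(U)\theta=0$. Therefore $s^n e(U)=e(U)(s-\theta)^n=0$ for large $n$.

(c) Let $i:A\to P$ be the inclusion, and let $D$ be the fibre of $C(U)\to i_*i^*C(U)$. Then $D(x)\simeq0$ for $x\in A$. Since $e(U)|_A=0$, the class $e(U)$ factors through $D$. Likewise $s\,e(U')$ factors through a diagram $D'$ that vanishes on $B$. Their product factors through $D\wedge D'$, which vanishes at every element of $P$. ∎

## 4. Proof of Theorem A

Inequality (2) forces $k\ge1$. If $k=1$, then $m\le r-2$, so $rm<(r-1)d$ and a generic PL map works.

Assume from now on that $k\ge2$. Since $q\le2r-2$, inequality (2) gives
$$m\le(2r-2)(k-1)+r-3\le 2(r-1)k-3.\tag{3}$$
Take $g$ and $F$ from Lemma 1. We look for a map $h:K\to\mathbb R^k$ such that $f=(g,h)$ has the required property.

### Step 1. Reduction to an Euler class

Choose a subdivision $K'$ of $K$ and a triangulation $L$ of $g(K)$ for which $g:K'\to L$ is simplicial. It is injective on each simplex. Let $P$ be the poset of nonempty simplices of $L$. Then $|P_{\le\tau}|=\tau$ and $\dim|P|\le m$.

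Let $S_\tau$ be the set of simplices of $K'$ that map onto $\tau$. Call an $r$-element subset $\{\sigma_1,\dots,\sigma_r\}\subset S_\tau$ *forbidden* if $\sigma_1\times\dots\times\sigma_r\subset Z$.

For $\tau'\le\tau$, taking the face over $\tau'$ defines a map $\partial:S_\tau\to S_{\tau'}$. This map need not be injective. However, the simplices of a forbidden set are pairwise disjoint, so $\partial$ maps each forbidden set bijectively onto a forbidden set. Hence precomposition with $\partial$ makes
$$M(\tau)=\{w:S_\tau\to\mathbb R^k\ :\ w\text{ is nonconstant on every forbidden set}\}$$
a diagram on $P$.

A section $(s_\tau)$ of $M$ defines a continuous map $h:K\to\mathbb R^k$ by
$$h(x)=s_{g(\sigma)}(g(x))(\sigma)\qquad\text{for }x\in\sigma\in K'.$$
Suppose that $(x_1,\dots,x_r)\in Z$ and that all $g(x_i)$ coincide. The simplices of $K'$ containing the $x_i$ in their interiors form a forbidden set, so the $h(x_i)$ do not all coincide. Thus a section of $M$ proves the theorem.

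The space $M(\tau)$ is the complement of finitely many linear subspaces of codimension $(r-1)k$. It is therefore $((r-1)k-2)$-connected. By (3) and Lemma 2(a), **it suffices to show that $e(M)=0$.**

### Step 2. Decomposition over the intersection poset

A nonempty family of forbidden sets is a hypergraph on $S_\tau$. Its connected components, including isolated points, form a partition of $S_\tau$. Call the partitions that arise in this way *flats*.

Write $\pi'\le\pi$ if $\pi'$ refines $\pi$. Flats are closed under the join $\vee$ of partitions. The *rank* of a flat is
$$\rho(\pi)=|S_\tau|-\#\{\text{blocks of }\pi\}\ \ge\ r-1.$$
For $\tau'\le\tau$, let $\partial\pi$ be the partition of $S_{\tau'}$ generated by the images of the blocks of $\pi$. It is a flat. Also $\rho(\partial\pi)\le\rho(\pi)$, because the rank is the least number of identifications of pairs that generate the partition.

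Let $Q$ be the poset of pairs $(\tau,\pi)$, where $\pi$ is a flat of $S_\tau$, with
$$(\tau',\pi')\le(\tau,\pi)\iff \tau'\le\tau\ \text{ and }\ \pi'\le\partial\pi.$$
Define a diagram on $Q$ by
$$U(\tau,\pi)=\{w:S_\tau\to\mathbb R^k\ :\ w\text{ is nonconstant on some block of }\pi\}\simeq S^{k\rho(\pi)-1}.$$

**Claim.** *The inclusions $M(\tau)\subset U(\tau,\pi)$ induce an isomorphism $H(P;C(M))\cong H(Q;C(U))$ that takes $e(M)$ to $e(U)$.*

Fix $\tau$ and omit it from the notation. For an upward closed set $J$ of flats, put $M_J=\bigcap_{\pi\in J}U(\pi)$. We show by induction on $|J|$ that
$$C(M_J)\longrightarrow\operatorname{holim}_{\pi\in J}C(U(\pi))\tag{4}$$
is an equivalence. If $J$ is empty, then $M_J$ is the whole vector space and both sides vanish.

Otherwise let $\pi_0$ be minimal in $J$. Put $J'=J\setminus\{\pi_0\}$ and $J''=J_{\ge\pi_0}$. Then $M_{J''}=U(\pi_0)$, and (4) is an equivalence for $J''$. Since $U(\pi)\cup U(\pi_0)=U(\pi\vee\pi_0)$, we have
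$$M_{J'}\cap M_{J''}=M_J,\qquad M_{J'}\cup M_{J''}=M_{J'\cap J''}.$$
These sets are open, so they form a homotopy pushout square. Applying $C$ gives a homotopy pushout of spectra, which is also a homotopy pullback. The right sides of (4) form a homotopy pullback too, because every chain in $J$ lies in $J'$ or in $J''$. This completes the induction.

Thus $C(M(\tau'))$ is the homotopy limit of $C(U)$ over the fibre of $Q\to P$ at $\tau'$. For $(\tau,\pi)$ with $\tau\ge\tau'$, the part of this fibre below $(\tau,\pi)$ has a greatest element, namely $(\tau',\partial\pi)$. By cofinality, $C(M)$ is the Kan extension of $C(U)$ along $Q\to P$. This proves the claim.

### Step 3. Flats of large rank give no obstruction

Let $R\subset Q$ be the downward closed set where $\rho\le q-2$. We show that the restriction map
$$H(Q;C(U))\longrightarrow H(R;C(U))$$
is injective.

Add the elements $x=(\tau,\pi)$ of $Q\setminus R$ one at a time, in increasing order. At each step, the fibre of the restriction map between homotopy limits is the mapping spectrum
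$$\operatorname{Map}\big(|Q_{\le x}|/|Q_{<x}|,\ \mathbb S^{k\rho}\big),\qquad \rho=\rho(\pi)\ge q-1 .$$
The quantity $\dim\tau+\rho(\pi)$ is at least $r-1$ on $Q$ and increases strictly along chains. Using (2), we get
$$\dim|Q_{\le x}|\le m+\rho-(r-1)\le (k-1)\rho+(r-2)+\rho-(r-1)=k\rho-1 .$$
So $\pi_0$ of each fibre vanishes, and injectivity follows.

Two blocks of size at least $r$ would give rank at least $2r-2>q-2$. Hence each flat in $R$ has exactly one block $T$ that is not a singleton, and
$$r\le|T|\le q-1<2r.$$
We write the elements of $R$ as $(\tau,T)$. Then $(\tau',T')\le(\tau,T)$ means that $\tau'\le\tau$ and $T'\subset\partial T$. Let $R_n\subset R$ be the part where $|T|=n$. For comparable elements of $R_n$, the map $\partial$ restricts to a bijection $T\to T'$.

From now on, restrict $U$ to $R$, and write $C=C(U)$ and $e=e(U)\in H(R;C)$. **It remains to show that $e=0$.**

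### Step 4. The transfer argument

**Claim.** *If $r$ is not a prime power, then $e=0$. If $r$ is a power of the prime $p$, then a power of $p$ annihilates $e$.*

Let $U^1(\tau,T)$ be the space of real-valued functions on $S_\tau$ that are nonconstant on $T$. Since $k\ge2$, there is a map of diagrams
$$U^1*U^1\to U,\qquad (w,w',t)\mapsto(tw,(1-t)w',0,\dots,0).$$
So it suffices to prove the claim for $e(U^1*U^1)$.

Let $\operatorname{sd}R$ be the poset of nonempty chains in $R$. Pull all diagrams back along $\max:\operatorname{sd}R\to R$. By cofinality, this does not change the groups $H$. Let $B$ consist of the chains along which $|T|$ is constant, and let $A$ consist of the other chains. We apply Lemma 2(c) to $\operatorname{sd}R=A\cup B$.

*The part $B$.* This poset is the disjoint union of the $\operatorname{sd}R_n$. Fix $0<j<n$. Over $R_n$, consider the functions whose restriction to $T$ is the indicator of a $j$-element subset. They form a subdiagram of $U^1$ as in Lemma 2(b), with $s=\binom nj$. Therefore a power of
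$$\gcd_{0<j<n}\binom nj$$
annihilates $e(U^1)|_{R_n}$. This gcd equals $p$ if $n$ is a power of a prime $p$, and equals $1$ otherwise. No $n$ with $r<n<q$ is a prime power. So $e(U^1)|_B$ is zero if $r$ is not a prime power, and is annihilated by a power of $p$ if $r$ is a power of $p$.

*The part $A$.* We construct a section of $U^1$ over $A$. Let $x'=(\tau',T')<x=(\tau,T)$ with $|T'|<|T|$. Define $\chi_{x',x}:S_\tau\to\{0,1\}$ as the indicator of
$$\{v\in T:\ \partial v\in T',\text{ and no other point of $T$ has the image }\partial v\}.$$
This set has at most $|T'|$ points, so $\chi_{x',x}$ vanishes somewhere on $T$.

Let $c=(x_0<\dots<x_j)\in A$, with $x_i=(\tau_i,T_i)$. Let $\Gamma(c)$ be the convex hull of the pullbacks to $S_{\tau_j}$ of all $\chi_{x_i,x_{i'}}$ with $|T_i|<|T_{i'}|$. These nonempty convex sets form a diagram on $A$. We check that $\Gamma(c)\subset U^1(x_j)$.

The image of $T_j$ contains $T_0$, and $|T_j|<2r\le2|T_0|$. Hence some $v_0\in T_0$ has exactly one preimage $v$ in $T_j$. Each $T_i$ contains a point over $v_0$, and every point of $T_i$ is the image of a point of $T_j$. So the image of $v$ in $S_{\tau_i}$ is the unique point of $T_i$ over $v_0$.

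It follows that every generator of $\Gamma(c)$ equals $1$ at $v$. Each generator also vanishes somewhere on $T_j$, because the image of $T_j$ contains every $T_{i'}$. A convex combination of generators therefore equals $1$ at $v$ and is less than $1$ at some other point of $T_j$.

Thus $\Gamma$ is a subdiagram of $U^1|_A$ with contractible values, and $e(U^1)|_A=0$. Lemma 2(c) now proves the claim.

This finishes the proof of Theorem A when $r$ is not a prime power.

### Step 5. The eigenvalue argument

Let $r$ be a power of $p$. By Step 4, it suffices to show that $e$ vanishes after localisation at $p$.

First, $e|_{R_r}=0$. Indeed, for $(\tau,T)\in R_r$ the set $T=\{\sigma_1,\dots,\sigma_r\}$ is forbidden, and $|(R_r)_{\le(\tau,T)}|=\tau$. For $y\in\tau$, let $x_i\in\sigma_i$ be the point over $y$. Then $\bar g(x_1,\dots,x_r)=0$, so by Lemma 1 the function
$$\sigma_i\longmapsto F(x_1,\dots,x_r)_i$$
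is nonconstant on $T$. By equivariance, it does not depend on the numbering of $T$. This gives a section of the diagram of nonconstant maps $T\to\mathbb R^k$ on $R_r$. Restriction to $T$ is an objectwise equivalence from $U|_{R_r}$ to that diagram. Hence
$$e\in I:=\ker\big(H(R;C)\to H(R_r;C)\big).$$

Next we construct an endomorphism of $C$. Define a diagram on $R$ by
$$U^+(\tau,T)=\{w:S_\tau\to\mathbb R^k\ :\ w\text{ is not identically zero on }T\}.$$
Regard vectors $v\in S^{k-1}$ as constant functions. The map
$$S^{k-1}*U\to U^+,\qquad(v,w,t)\mapsto tv+(1-t)w,$$
is natural. It is an objectwise homotopy equivalence, by the splitting of $(\mathbb R^k)^T$ into constant functions and functions with sum zero. Thus $C(U^+)\simeq\Sigma^kC$. Under this equivalence, the inclusion of the constants $\mathbb R^k\setminus\{0\}\to U^+$ induces $\Sigma^ke$.

Let $\lambda$ be a positive integer that is a primitive root modulo $p$. Define a self-map of $\mathbb R^k=\mathbb C\times\mathbb R^{k-2}$ by $\psi(z,y)=(z^\lambda,y)$. Since $\psi^{-1}(0)=\{0\}$, postcomposition with $\psi$ is an endomorphism of $U^+$. It has degree $\lambda^{|T|}$ on $U^+(\tau,T)$ and degree $\lambda$ on the constants. Desuspending, we obtain $\Psi:C\to C$ with
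$$\Psi e=\lambda e,\qquad \deg\Psi_{(\tau,T)}=\lambda^{|T|}.$$

Let $r<n<q$. Since $q\le r+p-1$, we have $0<n-r<p-1$. Also $p-1$ divides $r-1$. So $p-1$ does not divide $n-1$, and $\lambda^n-\lambda$ is prime to $p$.

Let $i:R_r\to R$ be the inclusion, and let $D$ be the fibre of $C\to i_*i^*C$. As $R_r$ is downward closed, $D$ vanishes on $R_r$ and agrees with $C$ elsewhere. Hence $\Psi-\lambda$ is an objectwise $p$-local equivalence of $D$. It therefore acts bijectively on $H(R;D)_{(p)}$.

The image of $H(R;D)$ in $H(R;C)$ is $I$. So $\Psi-\lambda$ acts surjectively on $I_{(p)}$. This $\mathbb Z_{(p)}$-module is finitely generated, because $\operatorname{holim}_RC$ is a finite homotopy limit of spheres. A surjective endomorphism of such a module is injective. Since $(\Psi-\lambda)e=0$, we conclude that $e=0$ in $I_{(p)}$. This proves Theorem A. ∎

## 5. Proof of Theorem B

In this section put $n=r^+$, a power of a prime $\ell$. The hypothesis is
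$$(n-1)d\le nm+n-r.\tag{5}$$
Let $\mathcal B(N)$ be the space of unordered $n$-point configurations in a space $N$. Let $W$ be the vector bundle on $\mathcal B(N)$ associated with the representation $W_n^1$. We write $\varepsilon$ for the ordinary Euler class, with $\mathbb F_\ell$ coefficients twisted by the orientation of the bundle.

We use the following computation of Blagojević and Ziegler [BZ], from the proof of their main theorem on configuration spaces. The nonvanishing statement goes back to Fuchs, Vassiliev and Karasev.

**Fact.** *For $b\ge2$, the space $\mathcal B(\mathbb R^b)$ is homotopy equivalent to a CW complex of dimension $(b-1)(n-1)$ with a single top cell. The Euler cocycle of $W^{\oplus(b-1)}$ takes the value $\pm1$ on that cell. The twisted integral coboundaries in this degree are generated by the $\binom nj$ with $0<j<n$. In particular, $\varepsilon(W^{\oplus(b-1)})\ne0$.*

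**Lemma 3.** *Assume (5). Let $N$ be a compact polyhedron with $\varepsilon(W^{\oplus(d+1)})\ne0$ on $\mathcal B(N)$. Then the $m$-skeleton $K$ of a sufficiently fine triangulation of $N$ has no almost $r$-embedding in $\mathbb R^d$.*

*Proof.* A nonzero cohomology class with field coefficients is detected on a compact set. So for a fine triangulation, the class is nonzero on $N^n_\Delta/\mathfrak S_n$.

Suppose that $f:K\to\mathbb R^d$ is an almost $r$-embedding. Let $J$ be a simplex with $n-r$ vertices, and extend $f$ continuously to $K*J$. Among any $n$ pairwise disjoint simplices of $K*J$, at least $r$ lie in $K$. So the extension is an almost $n$-embedding.

Send $\sum t_ix_i$ to the orthogonal projection of $(t_i,t_if(x_i))_{i=1}^n$ onto $W_n^{d+1}$. This gives an equivariant map on the deleted join,
$$(K*J)^{*n}_\Delta=K^{*n}_\Delta*[n]^{*(n-r)}\longrightarrow W_n^{d+1}\setminus\{0\},$$
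where $[n]$ is a set of $n$ points.

To each cell $\sigma_1\times\dots\times\sigma_n$ of $N^n_\Delta$, assign the subcomplex
$$\sigma_1^{(m)}*\dots*\sigma_n^{(m)}*[n]^{*(n-r)}$$
of the deleted join. This assignment is monotone and equivariant. Each skeleton $\sigma_i^{(m)}$ is $(m-1)$-connected, so the subcomplex is $(n(m+1)+n-r-2)$-connected.

The action on $N^n_\Delta$ is free. Mapping one orbit of cells at a time into the assigned subcomplexes, we get an equivariant map to the deleted join from the skeleton of $N^n_\Delta$ of dimension $n(m+1)+n-r-1$. By (5), this dimension is at least $(n-1)(d+1)$, which is the rank of $W^{\oplus(d+1)}$. So this bundle has a nowhere zero section over that skeleton of $N^n_\Delta/\mathfrak S_n$. Its Euler class must then vanish, a contradiction. ∎

### The case where $r$ is not a prime power

Take $N$ to be a $(d+2)$-simplex. The Fact shows that Lemma 3 applies. The resulting complex $K$ satisfies (DP) by the theorem of [AKS] quoted in the introduction. (The nonembeddability in this case can also be deduced from the balanced van Kampen–Flores theorem of [JVŽ].)

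### The case where $r$ is a power of $p$

Here $\ell\ne p$, because $r<n<2r$. We construct a $d$-manifold that satisfies the hypothesis of Lemma 3 and has an $\ell$-fold cover that embeds in $\mathbb R^d$. Characteristic classes are used in related ways in [Ka, KM].

**The manifold.** Let $\Lambda=S^{2n-1}/(\mathbb Z/\ell)$ be the standard lens space. Let $\eta$ be its canonical complex line bundle, and put $\gamma=c_1(\eta)\bmod\ell$. Then $\gamma^{n-1}\ne0$.

Since $d-2n>\dim\Lambda$, there is a real bundle $\zeta$ of rank $d-2n$ such that $T\Lambda\oplus\zeta\oplus\eta$ is trivial. Put $\xi=T\Lambda\oplus\zeta$, and let $N$ be the disc bundle of $\zeta\oplus\mathbb R$. Then
$$\dim N=d,\qquad TN|_\Lambda=\xi\oplus\mathbb R,\qquad \xi\oplus\eta\cong\mathbb R^{d+1}.$$
The pullback of $\zeta\oplus\mathbb R$ to $S^{2n-1}$ is stably trivial and has rank greater than $2n-1$, so it is trivial. Hence $N$ has an $\ell$-fold cover $\tilde N=S^{2n-1}\times D^{d-2n+1}$, which embeds in $\mathbb R^d$.

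**Every triangulation of $N$ satisfies (DP).** We need a section of the sphere bundle $E$ over $Y=N^r_\Delta/\mathfrak S_r$ associated with $W_r^d$. This bundle acquires a section on each of two coverings of $Y$.

* The first covering has $r$ sheets and marks one of the $r$ points. The indicator of the marked point gives a nonzero vector in $W_r^1\subset W_r^d$.
* The second has $\ell^r$ sheets and chooses a lift of each point to $\tilde N\subset\mathbb R^d$. The lifts are distinct, so they give a nonzero vector in $W_r^d$.

Triangulate $Y$, and consider the diagram $\sigma\mapsto E|_\sigma$ on its face poset. By Lemma 2(b), its Euler class is annihilated by a power of $r$ and by a power of $\ell$. So it is zero.

The spaces $E|_\sigma$ are $((r-1)d-2)$-connected, and $\dim Y\le rd\le2(r-1)d-3$. By Lemma 2(a), there is a map $Y\to E$ whose projection to $Y$ sends each simplex into itself. That projection is homotopic to the identity, so homotopy lifting gives a section of $E$. Thus $N$ satisfies (DP), and so do all its subcomplexes.

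**Lemma 3 applies to $N$.** Let $X\to\Lambda$ be the bundle whose fibre over $y$ is $\mathcal B(\xi_y\oplus\mathbb R)$. Shrinking the tangent spaces into small balls and applying the exponential map gives a map $X\to\mathcal B(N)$ compatible with $W$. On $X$ we have
$$\varepsilon(W^{\oplus(d+1)})=\pm\,\varepsilon(W\otimes\xi)\,\varepsilon(W\otimes\eta).$$

Cover $X$ by two open sets.

* In $X_1$, the $\xi$-components of the $n$ points are not all equal. There $W\otimes\xi$ has a nowhere zero section, so $\varepsilon(W\otimes\xi)$ vanishes.
* In $X_2$, the $\mathbb R$-components are pairwise distinct. They order the points, so $W$ is trivial there and $\varepsilon(W\otimes\eta)-\gamma^{n-1}$ vanishes.

The product of these two classes is therefore zero on $X=X_1\cup X_2$. This gives
$$\varepsilon(W^{\oplus(d+1)})=\pm\,\gamma^{n-1}\,\varepsilon(W\otimes\xi).$$

By the Fact, the twisted cohomology of the fibre $\mathcal B(\mathbb R^d)$ vanishes above degree $t=(d-1)(n-1)$. In degree $t$ it is one-dimensional, generated by the restriction $\omega$ of $\varepsilon(W\otimes\xi)$. So the top row of the Serre spectral sequence of $X\to\Lambda$ is $H^*(\Lambda;\mathbb F_\ell)\otimes\omega$.

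Our class is represented in that row by $\pm\gamma^{n-1}\otimes\omega\ne0$. No differential can hit the top row. Hence the class is nonzero on $X$, and so on $\mathcal B(N)$.

The $m$-skeleton of a fine triangulation of $N$ thus satisfies (DP), and by Lemma 3 it has no almost $r$-embedding in $\mathbb R^d$. This proves Theorem B. ∎

## References

* [AKS] S. Avvakumov, R. Karasev, A. Skopenkov, *Stronger counterexamples to the topological Tverberg conjecture*, Combinatorica 43 (2023); arXiv:1908.08731.
* [AMSW] S. Avvakumov, I. Mabillard, A. Skopenkov, U. Wagner, *Eliminating higher-multiplicity intersections, III. Codimension 2*, arXiv:1511.03501.
* [BFS] P. Blagojević, F. Frick, N. Sadovek, *The Admissible-Prescribable conjecture*, arXiv:2612.02152.
* [BK] A. Bousfield, D. Kan, *Homotopy Limits, Completions and Localizations*, Lecture Notes in Math. 304, Springer, 1972.
* [BZ] P. Blagojević, G. Ziegler, *Convex equipartitions via equivariant obstruction theory*, Israel J. Math. 200 (2014); arXiv:1202.5504.
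* [CJ] M. Crabb, I. James, *Fibrewise Homotopy Theory*, Springer, 1998.
* [GE] M. Gromov, Ya. Eliashberg, *Removal of singularities of smooth mappings*, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971).
* [JVŽ] D. Jojić, S. Vrećica, R. Živaljević, *Symmetric multiple chessboard complexes and a new theorem of Tverberg type*, J. Algebraic Combin. 46 (2017).
* [Ka] R. Karasev, *Multiplicity of continuous maps between manifolds*, preprint, 2010.
* [KM] D. Kishimoto, T. Matsushita, *Van Kampen–Flores theorem and Stiefel–Whitney classes*, arXiv:2304.08043.
* [KW] J. Klein, B. Williams, *Homotopical intersection theory, I*, Geom. Topol. 11 (2007).
* [MW] I. Mabillard, U. Wagner, *Eliminating higher-multiplicity intersections, II. The deleted product criterion in the r-metastable range*, arXiv:1601.00876.
* [Öz] M. Özaydin, *Equivariant maps for the symmetric group*, unpublished manuscript, 1987.
* [Sk] A. Skopenkov, *Eliminating higher-multiplicity intersections in the metastable dimension range*, arXiv:1704.00143.
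* [Sz] A. Szűcs, *The Gromov–Eliashberg proof of Haefliger's theorem*, Studia Sci. Math. Hungar. 17 (1982).
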